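\documentclass[11pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}

\theoremstyle{definition}
\newtheorem{Definition}{Definition}[section]
\newtheorem{Example}[Definition]{Example}
\newtheorem{Remark}[Definition]{Remark}
\newtheorem*{Questionx}{Question}
\theoremstyle{plain}
\newtheorem{Theorem}[Definition]{Theorem}
\newtheorem*{Theoremx}{Theorem}
\newtheorem{Lemma}[Definition]{Lemma}
\newtheorem{Corollary}[Definition]{Corollary}

\newcommand{\FF}{\mathbb F}
\newcommand{\PP}{\mathbb P}
\newcommand{\cA}{\mathcal A}
\newcommand{\cC}{\mathcal C}
\newcommand{\cJ}{\mathcal J}
\newcommand{\cK}{\mathcal K}
\newcommand{\OO}{\mathcal O}
\newcommand{\fg}{\mathfrak g}
\newcommand{\fh}{\mathfrak h}
\newcommand{\fm}{\mathfrak m}
\newcommand{\Car}{\mathsf C}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\rad}{rad}

\title{Weak Approximation on K3 Surfaces}
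\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{14J28, 14G12, 14G17}

\begin{document}

\begin{abstract}
We establish weak approximation over $\overline{\FF}_p(z)$ for ordinary K3 surfaces with a suitable pair of elliptic fibrations, e.g., for general quartics containing two skew lines. These surfaces are not uniruled, and yet finitely many formal arcs can always be matched to any order by a single rational curve. The proof combines a Lie algebra of logarithmic forms with a sieve for primitive points.
\end{abstract}

\maketitle

\section*{Introduction}

An \emph{arc} in a smooth projective variety $X$ over an algebraically closed field $k$ is a morphism $\Spec k[[z]]\to X$. We say that $X$ satisfies \emph{weak approximation over $k(z)$} if, for all arcs $\gamma_1,\dots,\gamma_r$, all distinct $c_1,\dots,c_r\in k$ and all $N$, there is a morphism $f:\PP^1\to X$ with
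\[
 f(c_s+z)\equiv\gamma_s(z)\pmod{z^N},\qquad s=1,\dots,r.
\]
In characteristic zero, rationally connected varieties have this property \cite{HT}. Over an uncountable field, no other varieties do. Over $\overline{\FF}_p$, however, countably many rigid curves might suffice, and K3 surfaces are the natural test case. The weakest form of this problem goes back to Bogomolov, see \cite{BT2}:

\begin{Questionx}
Does every point of a K3 surface over $\overline{\FF}_p$ lie on a rational curve?
\end{Questionx}

Bogomolov and Tschinkel \cite{BT2} gave a positive answer for Kummer surfaces. Following \cite{BT1,BHT}, Li and Liedtke \cite{LL} found infinitely many rational curves on K3 surfaces of odd Picard rank. Tayou \cite{Ta} did so for non-isotrivial elliptic K3 surfaces in every characteristic, and Chen, Gounelas and Liedtke \cite{CGL} for all K3 surfaces in characteristic $\neq2,3$. These existence results do not prescribe any local behavior of the curves. Zou \cite{Zo} recently proved that supersingular K3 surfaces of Artin invariant at most $9$ are unirational. But even a unirational K3 surface may fail weak approximation, as shown by Valloni \cite{Va}. Our main result is

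\begin{Theoremx}
Let $X$ be an ordinary K3 surface over $\overline{\FF}_p$, $p\geq5$, with two genus one fibrations such that $(\pi_1,\pi_2):X\to\PP^1\times\PP^1$ is dominant and separable. Assume that
\begin{enumerate}
\item $\pi_1$ has a section, and its singular fibers are of type $\mathrm I_1$,
\item $\pi_2$ has a fiber of type $\mathrm I_1$, and its fibers through the nodes of $\pi_1$ are smooth and ordinary.
\end{enumerate}
Then $X$ satisfies weak approximation over $\overline{\FF}_p(z)$.
\end{Theoremx}

This applies to a Zariski-general quartic containing two skew lines. Note that an ordinary K3 surface is not uniruled, so all of its rational curves are rigid.

As in \cite{BT1,SD}, we move a given curve by multiplication along the fibers. On jets, multiplication by an integer that is $p$-adically close to $1$ acts like a translation, and these translations form algebraic families. Using that $X$ is ordinary, we show that they act transitively on jets. The difficulty is that a translation comes from a multiplication only if a certain point of an elliptic curve over a finite field is a multiple of another one. We arrange this along a whole chain of translations by a sieve. For smooth arcs, this needs fewer assumptions:

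\begin{Theoremx}
Let $X$ be an ordinary K3 surface over $\overline{\FF}_p$, $p\geq5$, with two genus one fibrations such that $(\pi_1,\pi_2)$ is dominant and separable, and such that both $j$-invariants have a pole of order prime to $p$. Then finitely many immersive arcs centered on smooth fibers of $\pi_1$ can be matched to any order by a single rational curve.
\end{Theoremx}

We do not settle Bogomolov's question for K3 surfaces without elliptic fibrations.

We proceed as follows.

In Section \ref{sec:gen}, we set up the self-maps of $X$ and their action on jets, and we recall what we need from Serre--Tate theory.

In Section \ref{sec:trans}, we introduce \emph{transported forms}. They are fixed by the Cartier operator and span a large Lie algebra, which gives transitivity on jets.

In Section \ref{sec:sieve}, we realize chains of translations by self-maps.

In Section \ref{sec:main}, we deduce both theorems. Singular arcs are reduced to smooth ones by extracting roots on the Tate curve.

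\section{Generalities}
\label{sec:gen}

Throughout, $k=\overline{\FF}_p$ with $p\geq5$, and $(X,\pi_1,\pi_2)$ satisfies the assumptions of the second theorem. These follow from the assumptions of the first.

\begin{Definition}
A tuple of arcs $(\gamma_1,\dots,\gamma_r)$ in $X$ is \emph{approximable} if, for every $N$, there are a morphism $f:\PP^1\to X$ and arcs $h_s$ in $\PP^1$ with $f\circ h_s\equiv\gamma_s\bmod z^N$ for all $s$.
\end{Definition}

Since $\PP^1$ satisfies weak approximation, $X$ does so as soon as every tuple is approximable. If $(\gamma_s)$ is approximable and $g:X\dashrightarrow X$ is defined at the generic points of the $\gamma_s$, then $(g\circ\gamma_s)$ is approximable. Indeed, $g$ is $z$-adically continuous on its domain in $X(k((z)))$.

Let $B_i\subset\PP^1$ be the locus of smooth fibers of $\pi_i$, and let $J_i\to B_i$ be the Jacobian. We fix an ample divisor $H$, of degree $\delta_i$ on the fibers of $\pi_i$. For $x$ on a smooth fiber $F$ of $\pi_i$ and an integer $m$ divisible by $p$, we set
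\[
 \iota_i(x):=[\delta_ix-H|_F]\in J_i,\qquad \varphi_{i,m}(x):=x+m\,\iota_i(x).
\]
\'Etale locally on $B_i$, the map $\varphi_{i,m}$ is multiplication by $1+m\delta_i$ followed by a translation. Thus it is finite and \'etale on $\pi_i^{-1}(B_i)$. A \emph{word} is a composition of such maps. It is \emph{regular} at $x$ if each factor is applied at a point of a smooth fiber of its fibration. In this case it is \'etale at $x$.

Let $\Car$ be the Cartier operator. Since $X$ is ordinary, there is a $2$-form $\omega\neq0$ with $\Car\omega=\omega$. It is invariant under translation by local sections of $J_i$. \'Etale locally around an ordinary fiber of $\pi_i$, there is a translation invariant vertical vector field $\xi_i\neq0$ with $\xi_i^p=\xi_i$, unique up to $\FF_p^\times$. The form
\[
 \alpha_i:=\omega(\xi_i,-)
\]
comes from the base and has no zeros. The Kodaira--Spencer map sends the square of the invariant differential dual to $\xi_i$ to a $1$-form on the base, which we write as $\kappa_i\alpha_i$. Thus $\kappa_i$ is a regular function on an \'etale cover of the ordinary locus in $B_i$.

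\begin{Lemma}
\label{lem:ST}
\begin{enumerate}
\item We have $\Car\alpha_i=\alpha_i$.
\item The function $\kappa_i$ is not constant.
\item Let $b\in B_i$ have an ordinary fiber and let $M\geq1$. There is an \'etale local section $\sigma$ of $J_i$ at $b$ such that translation by $p^M\sigma$ fixes this fiber pointwise, with differential $v\mapsto v+\kappa_i(b)\,\alpha_i(v)\,\xi_i$ along it.
\end{enumerate}
\end{Lemma}

\begin{proof}
Over the completion at $b$, we choose a section through a given point of the fiber and identify the formal group with $\widehat{\mathbb G}_m$, with coordinate $t$. Then we may take $\xi_i=t\partial_t$, so that $\omega=d\log t\wedge\alpha_i$ and $\Car\omega=d\log t\wedge\Car\alpha_i$. This gives (1).

At a pole of the $j$-invariant of order prime to $p$, a base change of degree at most $2$ turns $\pi_i$ into a Tate curve whose parameter $q$ has valuation prime to $p$. The pull-back of $\omega$ is regular on the smooth locus of this model, and so $\alpha_i$ is regular. But $\kappa_i\alpha_i$ is a non-zero multiple of $d\log q$, which has a pole. This gives (2).

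Finally, let $\sigma$ pass through a point of exact order $p^M$. By the construction of the Serre--Tate parameter $q$, the point $p^M\sigma$ of $\widehat{\mathbb G}_m$ equals $q$ to first order, up to an exponent prime to $p$. Moreover, $d\log q$ is the Kodaira--Spencer form \cite[Theorems 2.1 and 3.7.1]{Ka}. Replacing $\sigma$ by a multiple, we obtain (3).
\end{proof}

Let $X^\circ\subset X$ be the dense open set of points at which both fibers are smooth and ordinary, $\kappa_1\kappa_2\neq0$, and $\alpha_1\wedge\alpha_2\neq0$.

\begin{Lemma}
\label{lem:pull}
Let $x_1,\dots,x_r$ lie on smooth fibers of one of the two fibrations. Then there are points $x_s'\in X^\circ$ and a word $g$, regular at the $x_s'$, with $g(x_s')=x_s$.
\end{Lemma}

\begin{proof}
Say the fibration is $\pi_1$. The number of preimages of $x_s$ under $\varphi_{1,m}$ tends to infinity with $m$. For large $m$, one of them thus lies on a fiber of $\pi_2$ that meets $X^\circ$. For large $m'$, this point has a preimage in $X^\circ$ under $\varphi_{2,m'}$.
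\end{proof}

We now fix $N\geq2$ and $M$ with $p^M\geq N$, and we set $A:=k[z]/(z^N)$. Let $\cJ$ be the variety of closed immersions $\Spec A\to X^\circ$, which we call \emph{jets}. It is smooth and irreducible of dimension $2N$.

Let $\gamma\in\cJ$ have center $x$, let $E$ be the fiber of $J_i$ over $\pi_i(x)$, and let $a\in E(k)$. We lift $a$ to $\widetilde a\in J_i(A)$ over $\pi_i\circ\gamma$ and define
\[
 a*\gamma:=\gamma+p^M\widetilde a.
\]
Over $A$, the $M$-th Frobenius twist of $J_i$ is the constant curve $E^{(p^M)}$, and the $M$-fold Frobenius $F^M$ sends $\widetilde a$ to the constant point $F^Ma$. Writing $V$ for Verschiebung, we get
\begin{equation}
\label{eq:V}
 a*\gamma=\gamma+V^M(F^Ma).
\end{equation}
So $a*\gamma$ is independent of the lift and is a morphism in $(\gamma,a)$. If it lies in $\cJ$, we say that it arises from $\gamma$ by a \emph{step} along $\pi_i$ with \emph{parameter} $a$. The inverse of a step is a step. Steps are related to words by
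\begin{equation}
\label{eq:step}
 \varphi_{i,\,p^Mm}\circ\gamma=\bigl(m\,\iota_i(x)\bigr)*\gamma.
\end{equation}
Finally, $dV$ sends the Frobenius twist of $\xi_i$ to $\xi_i^p=\xi_i$. Hence the curve $e\mapsto\gamma+V^Me$, $e\in E^{(p^M)}$, has the tangent vector $\xi_i\circ\gamma$ at $e=0$, up to a non-zero constant.

\section{Transported forms and transitivity on jets}
\label{sec:trans}

The goal of this section is to show that no proper closed subset of $\cJ$ is stable under steps. We filter a Lie algebra of vector fields by order of vanishing, as in \'E.~Cartan's theory of pseudogroups. In characteristic $p$, brackets produce only exact forms, and we reach the remaining directions with the Cartier operator.

\begin{Definition}
A \emph{move} is the \'etale germ of a translation by $p^M\sigma$, where $\sigma$ is a local section of $J_1$ or $J_2$, with source and target in $X^\circ$. A \emph{transported form} at $x\in X^\circ$ is a germ $g^*\alpha_i$, where $g$ is a composition of moves starting at $x$. We denote by $\fh_x$ the $k$-span of the transported forms, and by $\overline\fh_x$ its closure in the space of formal $1$-forms at $x$.
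\end{Definition}

Moves preserve $\omega$, and they act on jets by steps. By Lemma \ref{lem:ST}, every transported form $\beta$ is closed and satisfies $\Car\beta=\beta$. Its germs at nearby points are transported forms as well. Two moves take any point to a dense open subset of $X^\circ$. Thus any two points of $X^\circ$ are joined by moves, which identify their spaces $\fh_x$.

We identify vector fields with $1$-forms via $\omega$. The bracket of two closed forms is then exact.

\begin{Lemma}
\label{lem:lie}
The space $\overline\fh_x$ is a Lie algebra.
\end{Lemma}

\begin{proof}
By transport, it suffices to show that the Lie derivative $L_{\xi_i}\beta$ lies in $\overline\fh_x$ for every $x$ and every transported form $\beta$ at $x$. Given $n$, we choose $M'\geq M$ with $p^{M'}>n$. On $\Spec\OO_{X,x}/\fm^{n+1}$, translation by $p^{M'}\sigma$ equals translation $\tau_e$ by $V^{M'}e$, where $e=F^{M'}\sigma(\pi_i(x))$, as in \eqref{eq:V}. For $e$ in an \'etale neighborhood of $0$, the class of $\tau_e^*\beta$ modulo $\fm^n$ is a regular function of $e$. Its values lie in the image of $\fh_x$, which is a finite-dimensional vector space. Hence so does its derivative at $e=0$, which is a non-zero multiple of $L_{\xi_i}\beta$.
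\end{proof}

For $d\leq3$, let $\fh^{(d)}\subset\Sym^dT_x^*$ consist of zero and of the polynomials whose differential is the leading term of an element of $\fh_x$. Since $p\geq5$, all leading terms with coefficients of degree at most $2$ arise in this way. Clearly, $\fh^{(1)}=T_x^*$.

\begin{Lemma}
\label{lem:cubic}
We have $\fh^{(d)}=\Sym^dT_x^*$ for $d\leq3$.
\end{Lemma}

\begin{proof}
Lemma \ref{lem:ST}(3) gives moves $T_1,T_2$ that fix $x$ and act on $T_x$ by transvections with distinct axes. Their logarithms generate $\mathfrak{sl}_2$, which acts irreducibly on $\Sym^dT_x^*$ for $d<p$. So each $\fh^{(d)}$ is zero or everything. If $\fh^{(3)}\neq0$, then brackets with $\fh^{(1)}$ show $\fh^{(2)}\neq0$, and we are done.

Suppose that $\fh^{(3)}=0$, which then holds at all points of $X^\circ$. We choose transported forms $\beta_1,\dots,\beta_n$ whose $1$-jets are a basis of the $1$-jets of $\fh_x$. Here $n=2$ or $n=5$, and they remain such a basis at all points $y$ near $x$. Let $\beta$ be any transported form. In local coordinates, there are unique regular functions $f_a$ with
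\[
 \partial^I\beta=\sum_af_a\,\partial^I\beta_a\qquad\text{for }|I|\leq1.
\]
The form $\beta-\sum f_a(y)\beta_a\in\fh_y$ has zero $1$-jet at $y$, and thus zero $2$-jet. So the displayed identity also holds for $|I|=2$. Differentiating it, we find $\sum df_a\otimes\partial^I\beta_a=0$ for $|I|\leq1$, and thus $df_a=0$. With $\OO:=\widehat\OO_{X,x}$, we conclude
\[
 \overline\fh_x\subset\OO^p\beta_1\oplus\dots\oplus\OO^p\beta_n.
\]

First, let $n=5$. The Poisson brackets of $\fh^{(2)}$ with $\fh^{(d)}$ span $\fh^{(d)}$ for $d=1,2$. Hence $\overline\fh_x$ contains five exact forms with independent $1$-jets, and these generate the $\OO^p$-module above. Then $\alpha_1$ is exact, contradicting $\Car\alpha_1=\alpha_1\neq0$.

Now let $n=2$, and take $\beta_a=\alpha_a$. If $\beta=h_1^p\alpha_1+h_2^p\alpha_2$ is a transported form, then $\Car\beta=\beta$ gives $h_a=h_a^p$, that is, $h_a\in\FF_p$. At $x$ we have
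\[
 T_1^*\alpha_2=\alpha_2+\kappa_1\,\alpha_2(\xi_1)\,\alpha_1.
\]
As $x$ is arbitrary, the non-zero function $\kappa_1\alpha_2(\xi_1)$ takes its values in $\FF_p$, and so it is locally constant. The same holds for $\kappa_2\alpha_1(\xi_2)=-\kappa_2\alpha_2(\xi_1)$. Thus $\kappa_1/\kappa_2$ is locally constant. Then $\kappa_1$ is constant along both fibrations, contradicting Lemma \ref{lem:ST}(2).
\end{proof}

\begin{Lemma}
\label{lem:eval}
For every $\gamma\in\cJ$ with center $x$, the evaluation map $\fh_x\to\gamma^*\Omega_X^1\cong A^2$ is surjective.
\end{Lemma}

\begin{proof}
We choose formal coordinates $u,v$ at $x$ with $\gamma=(z,0)$. The power series $h$ with $dh\in\overline\fh_x$ are closed under the Poisson bracket. Taking brackets with $\fh^{(2)}$ and using Lemma \ref{lem:cubic}, we see that their leading terms include all homogeneous polynomials of degree at most $3$. Up to a common constant, the brackets of leading terms satisfy
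\begin{align*}
 \{u^3,uv^2\}&=6u^3v,& \{u^av,u^2v\}&=(a-2)u^{a+1}v,\\
 \{u^3,u^av\}&=3u^{a+2},& \{u^{a-1}v,u^3v\}&=(a-4)u^{a+1}v.
\end{align*}
Since $p$ does not divide both $a-2$ and $a-4$, all monomials $u^a$ and $u^av$ occur as leading terms. So, modulo $v^2$ and any power of $\fm$, the series $h$ can be any $h_0(u)+h_1(u)v$. Therefore, the image of the evaluation map contains all $h_0'(z)\,du+h_1(z)\,dv$.

It remains to show that the restrictions of $\fh_x$ to the curve $v=0$ give every $\eta\in k[[u]]\,du$ modulo $u^n$, for all $n$. We know this for exact $\eta$. By induction on $n$, there are transported forms $\beta_j$ and constants $c_j$ such that, on this curve,
\[
 \Car\eta\equiv\sum c_j\beta_j\pmod{u^{\lfloor n/p\rfloor}}.
\]
Since $\Car\beta_j=\beta_j$, the image of $\eta-\sum c_j^p\beta_j$ under $\Car$ vanishes modulo $u^{\lfloor n/p\rfloor}$. Hence $\eta-\sum c_j^p\beta_j$ is exact modulo $u^n$, which finishes the proof.
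\end{proof}

\begin{Theorem}
\label{thm:trans}
A non-empty closed subset $Z\subset\cJ$ that is stable under steps is equal to $\cJ$.
\end{Theorem}

\begin{proof}
We give $Z$ its reduced structure and choose a smooth point $\gamma\in Z$ with center $x$. A composition $g$ of moves induces an isomorphism between the \'etale germs of $(\cJ,Z)$ at $\gamma$ and at $g\circ\gamma$. By the last remark of Section \ref{sec:gen}, the field $\xi_i$ is tangent to $Z$ at $g\circ\gamma$. Thus every transported form evaluates to a tangent vector of $Z$ at $\gamma$. By Lemma \ref{lem:eval}, these vectors span $T_\gamma\cJ=\gamma^*T_X$.
\end{proof}

A \emph{chain} is a sequence of steps that alternate between $\pi_1$ and $\pi_2$.

\begin{Corollary}
\label{cor:chain}
There is an even integer $n$ such that, for every $\gamma\in\cJ$ and either choice of the first fibration, the end points of the chains of length $n$ starting at $\gamma$ are dense in $\cJ$.
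\end{Corollary}

\begin{proof}
The closures $Z_m$ of the sets of end points after $m$ steps are irreducible and increasing. So $Z_m=Z_{m+2}$ for some $m\leq2\dim\cJ$, and this $Z_m$ is stable under steps.
\end{proof}

\section{Realizing chains by self-maps}
\label{sec:sieve}

By \eqref{eq:step}, a step is induced by a word if its parameter is a multiple of $\iota_i(x)$. In this section, we find chains all of whose steps have this property. This is a question about primitive points in the sense of Lang and Trotter. We treat small primes by Kummer theory, in the spirit of \cite{BT2,Po}. For the largest primes, we use the counting argument of Gupta and Murty \cite{GM}, see also \cite{HV}.

A set $\cC$ of integral curves meeting $X^\circ$ is called \emph{stable} if it contains every image $\varphi_{i,m}(C)$, $C\in\cC$, that meets $X^\circ$. We fix an infinite stable set $\cC$, and for each $C\in\cC$ a smooth dense open subset $C^\circ\subset C\cap X^\circ$.

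\begin{Lemma}
\label{lem:indep}
For every $d$, there are curves $C_1,\dots,C_d\in\cC$, a connected curve $R$ \'etale over $B_1$, and $B_1$-morphisms $y_j:R\to C_j^\circ$, such that the sections $\iota_1(y_1),\dots,\iota_1(y_d)$ are linearly independent over $\mathbb Z$.
\end{Lemma}

\begin{proof}
In this proof, we take $N=2$ and $M=1$, so that $\cJ$ is the variety of non-zero tangent vectors of $X^\circ$. Consider the closure of the set of tangent vectors to the curves $C^\circ$. Let $Z\neq\emptyset$ be the union of its components that dominate $X$. If $\zeta$ is a generic point of $Z$, with center $x$, then $(m\,\iota_i(x))*\zeta\in Z$ for all $m$, by \eqref{eq:step}. The point $\iota_i(x)$ has infinite order, and so its multiples are dense in their fiber. Thus $Z$ is stable under steps, and $Z=\cJ$ by Theorem \ref{thm:trans}.

Let $K$ be a separable closure of $k(B_1)$, and consider the $K$-points $y$ of the generic fiber of $\pi_1$ that lie on curves of $\cC$. If the lemma fails, their differences generate a group $\Gamma\subset J_1(K)$ of finite rank. Then $\Gamma/p\Gamma$ is finite. So all $y$ are of the form $y_a+p\sigma$, with finitely many $y_a$ and with $\sigma\in J_1(K)$. A general tangent vector to a curve of $\cC$ is therefore either vertical, or it arises by one step from a tangent vector to one of finitely many curves. These vectors form a set of dimension at most $3$, contradicting $Z=\cJ$.
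\end{proof}

We will use Igusa's theorems \cite{Ig1,Ig2} for a non-isotrivial ordinary elliptic scheme. Its geometric monodromy group is open in $\SL_2(\mathbb Z_\ell)$ for $\ell\neq p$, equal to it for almost all $\ell$, and open in $\mathbb Z_p^\times$ for $\ell=p$. Here and below, $T_p$ denotes the \'etale Tate module, and division by $p$ is performed after perfection. If $P$ is a section of infinite order, then for almost all $\ell$ the geometric monodromy group of the $\ell$-division points of $P$ is $\FF_\ell^2\rtimes\SL_2(\FF_\ell)$. Indeed, otherwise the vanishing of $H^1(\SL_2(\FF_\ell),\FF_\ell^2)$ would make $P$ divisible by $\ell$ in the finitely generated Mordell--Weil group.

\begin{Lemma}
\label{lem:small}
Let $W$ be a smooth geometrically connected variety over $\FF_q$. Let $D_\beta:W\to\cA_\beta$ be finitely many dominant morphisms to abelian schemes $\cA_\beta\to U_\beta$. Assume that
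\begin{enumerate}
\item one $\cA_\beta$ is a product of ordinary elliptic curves over $\Spec\FF_q$, and each of the others is a power of a non-isotrivial ordinary elliptic scheme over a smooth curve,
\item $W\to U_\beta\times U_{\beta'}$ is dominant for $\beta\neq\beta'$.
\end{enumerate}
Let $S$ be the set of primes up to some $\ell_0\geq p$. Then $\pi_1(W)$ has a finite quotient $G_S$, whose order has all its prime factors in $S$, with the following property. There is a conjugacy class in $G_S$ such that all $D_\beta(w)$ have order prime to $S$ whenever the Frobenius of $w$ lies in this class.
\end{Lemma}

\begin{proof}
For $\ell\in S$, the $\ell$-power division points of $D_\beta$ give an affine action of $\pi_1(W)$ on $V_\beta:=T_\ell\cA_\beta\otimes\mathbb Q_\ell$. Let $\fg_\beta$ be the Lie algebra of its image, and let $\fg\subset\bigoplus\fg_\beta$ be that of the joint image.

Since $D_\beta$ is dominant, $\pi_1(W)$ has open image in $\pi_1(\cA_\beta)$, and so $\fg_\beta$ contains the translations $V_\beta$. The quotient $\fg_\beta/V_\beta$ is reductive. It contains the logarithm of a Frobenius element, which is invertible on $V_\beta$. Hence $[\fg_\beta,\rad\fg_\beta]=V_\beta$. It follows that $[\fg,\rad\fg]$ is a $\fg$-submodule of $\bigoplus V_\beta$ that surjects onto each summand. By (2) and Igusa's theorems, different summands have no simple subquotient in common. Thus $\fg$ contains $\bigoplus V_\beta$.

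Let $G$ be the joint image for all $\beta$ and all $\ell\in S$. The image for a single $\ell$ is virtually pro-$\ell$, so $G$ is open in the product of these images. Therefore $G$ contains an open subgroup of the translations $T:=\prod_{\ell,\beta}T_\ell\cA_\beta$. A sufficiently divisible power of a Frobenius element has its translation part in this subgroup. Hence $G$ contains an element $(g_0,0)$ such that $g_0-1$ is injective on $T$.

All $(g,v)\in G$ close to $(g_0,0)$ satisfy $v\in(g-1)T$. If such an element is the Frobenius of $w\in W(\FF_Q)$, then it fixes a compatible system of division points. So $D_\beta(w)$ is divisible by all powers of all $\ell\in S$ in the finite group of $\FF_Q$-points of its fiber, and its order is prime to $S$. We take for $G_S$ a sufficiently large finite quotient of $G$.
\end{proof}

\begin{Lemma}
\label{lem:large}
Let $E\to U$ be a non-isotrivial ordinary elliptic scheme over a smooth geometrically connected curve over $\FF_q$. For a power $Q$ of $q$ and a sufficiently large prime $\ell$, let $n_1(\ell)$ be the number of $b\in U(\FF_Q)$ such that $\ell$ divides $\#E_b(\FF_Q)$. Let $n_2(\ell)$ count those among them with $E_b[\ell]\subset E_b(\FF_Q)$. Given a section $P$ of infinite order, let $n_3(\ell)$ count those among them with $P(b)\in\ell E_b(\FF_Q)$. Then, with constants independent of $Q$ and $\ell$:
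\begin{enumerate}
\item If $\ell\leq Q^{1/8}$, then $n_1(\ell)\ll Q/\ell$ and $n_2(\ell),n_3(\ell)\ll Q/\ell^2$.
\item If $\ell>Q^{1/8}$, then $n_1(\ell)\ll Q^{9/10}$.
\item Given linearly independent sections $P_1,\dots,P_{16}$, there are $o(Q)$ points $b\in U(\FF_Q)$ such that the $P_j(b)$ lie in a subgroup of order at most $2Q^{7/8}$.
\end{enumerate}
\end{Lemma}

\begin{proof}
Consider the covers of $U$ parametrizing non-zero $\ell$-torsion points, and pairs of distinct $\ell$-division points of $P$. They are geometrically connected of degree less than $\ell^4$, and they are tame since $p\geq5$. Their genus is thus $O(\ell^4)$. By the Weil bound, they have $O(Q)$ rational points if $\ell\leq Q^{1/8}$. A point counted by $n_1$ or $n_2$ gives at least $\ell-1$ or $\ell^2-1$ points on the first cover, respectively. A point counted by $n_3$ gives at least $\ell(\ell-1)$ points on the second. This proves (1).

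If $\ell>Q^{1/8}$, then only $O(Q^{3/8})$ Frobenius traces are possible. The number of ordinary elliptic curves over $\FF_Q$ with a given trace is a Kronecker class number \cite{Sc}, which is $O(Q^{1/2+\varepsilon})$. This proves (2).

In (3), the pigeonhole principle gives a non-trivial relation $\sum m_jP_j(b)=0$ with $|m_j|\leq Y:=(2Q^{7/8})^{1/16}$. The section $\sum m_jP_j$ is non-zero of height $O(Y^2)$, and so it has $O(Y^2)$ zeros. In total, there are $O(Y^{18})=O(Q^{63/64})$ such $b$.
\end{proof}

\begin{Theorem}
\label{thm:sieve}
For all $\gamma_1,\dots,\gamma_r\in\cJ$, there are a curve $C\in\cC$, jets $\gamma_s'$ contained in $C^\circ$, and a word $g$, regular at their centers, such that $g\circ\gamma_s'=\gamma_s$ for all $s$.
\end{Theorem}

\begin{proof}
\emph{The variety of chains.}
Let $n$ be as in Corollary \ref{cor:chain}. The variety $\cK$ of all chains of length $n$ beginning with $\pi_1$ is irreducible, and it dominates $\cJ\times\cJ$ via start and end point. Let $\cK^\circ\subset\cK$ be a dense open subset that is flat over $\cJ\times\cJ$. We apply Lemma \ref{lem:indep} with $d=121r$. Consider the variety parametrizing
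\begin{itemize}
\item immersive jets $\rho_1,\dots,\rho_r$ in $R$, and
\item for each $j\leq d$ and $s\leq r$, a chain of length $5n$ from $y_j\circ\rho_s$ to $\gamma_s$ whose second, third and fourth segments of length $n$ lie in $\cK^\circ$.
\end{itemize}
Suppose that we forget one of these three segments in each chain. What remains are the $\rho_s$, unconstrained chains running forward from the $y_j\circ\rho_s$, and unconstrained chains running backward from the $\gamma_s$. These \emph{free data} form an irreducible variety. By Corollary \ref{cor:chain}, its loose ends dominate $(\cJ\times\cJ)^{rd}$. So our variety is non-empty, and it is flat over the free data. Let $W$ be a smooth dense open subset of one of its reduced irreducible components. Then $W$ dominates the free data, for every choice of the forgotten segments.

Each step $\nu$, along $\pi_i$ say, gives a map $x_\nu:W\to X^\circ$, the center of its source. It also gives a base point $b_\nu=\pi_i(x_\nu)$, an elliptic scheme $E_\nu=b_\nu^*J_i$, its parameter $D_\nu\in E_\nu(W)$, and the section $P_\nu=\iota_i(x_\nu)$. We call $\nu$ \emph{initial}, \emph{middle} or \emph{final} according to its position in its chain. Then:
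\begin{enumerate}
\item[(a)] For a middle step, $x_\nu:W\to X$ and $D_\nu:W\to J_i$ are dominant.
\item[(b)] For each $s$, the $d$ initial steps have a common base point, and their parameters dominate the $d$-fold fiber power of $J_1$.
\item[(c)] The final steps have constant $E_\nu$, and their parameters dominate the product of these curves.
\item[(d)] The base points of two distinct non-final steps are algebraically independent, unless both steps are initial with the same $s$.
\end{enumerate}
Indeed, we can forget segments that avoid any two given steps, so it suffices to check this on the free data. There it holds because $\pi_1$ and $\pi_2$ are non-constant on each other's smooth fibers: each middle base point varies with the parameter chosen just before it.

Let everything be defined over $\FF_q$, and let $Q$ be a large power of $q$. We call a prime $\ell$ \emph{bad} for $w\in W(\FF_Q)$ if one of the following holds:
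\begin{enumerate}
\item[(i)] For some non-final step $\nu$, the point $P_\nu(w)$ does not generate the $\ell$-primary part of $E_{\nu,w}(\FF_Q)$.
\item[(ii)] For two non-final steps in the same position of chains $(j,s)$ and $(j,s')$ with $s\neq s'$, the prime $\ell$ divides both group orders.
\end{enumerate}
We make one exception: (i) is not counted if $\nu$ is initial, $\ell>Q^{1/8}$, and the $\ell$-primary part is cyclic.

\emph{Small and medium primes.}
For large $\ell$, the geometric monodromy group governing a condition (i) is $\FF_\ell^2\rtimes\SL_2(\FF_\ell)$. By (d), the one governing a condition (ii) is $\SL_2(\FF_\ell)^2$. Condition (i) says that the Frobenius $(g,v)$ has $g=1$, or that $g$ has the eigenvalue $1$ and $v\in\operatorname{im}(g-1)$. Among the matrices of given determinant, the proportion with eigenvalue $1$ is at most $1/(\ell-1)$. So each condition holds for a proportion at most $2/\ell^2$ of the relevant coset.

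Let $n_0$ be the number of conditions. We choose $\ell_0$ such that these monodromy statements and Lemma \ref{lem:large} hold for all $\ell>\ell_0$, and such that $\sum_{\ell>\ell_0}2n_0/\ell^2<1/2$. We also require that the set $S$ of primes up to $\ell_0$ contains the prime factors of $p\delta_1\delta_2$ and of the orders of the points $\iota_2(\gamma_s(0))$.

By (a)--(d), Lemma \ref{lem:small} applies to the $D_\nu$, grouped as in (a), (b) and (c). Let $W_Q\subset W(\FF_Q)$ be the set of points whose Frobenius lies in the resulting class of $G_S$. For $w\in W_Q$, all $D_\nu(w)$ have order prime to $S$. We let $Q\to\infty$, with $\log_qQ$ in a suitable arithmetic progression. By Chebotarev's theorem \cite[Section 9.7]{KS}, the density of $W_Q$ tends to some $c>0$.

For $\ell>\ell_0$, the monodromy groups above are generated by elements of order $\ell$, so they have no non-trivial quotient in common with a subgroup of $G_S$. By Chebotarev's theorem for the joint cover, $\ell$ is thus bad for a proportion at most $2n_0/\ell^2+o(1)$ of $W_Q$. Hence, for every fixed $L$, the points of $W_Q$ without a bad prime in $(\ell_0,L]$ have density at least $c/2-o(1)$ in $W(\FF_Q)$.

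\emph{Large primes.}
We claim that the points with a bad prime $\ell>L$ have density $O(1/L)+o(1)$, where the implied constant is independent of $L$. Pull-back along a fixed dominant morphism multiplies densities by a bounded factor, up to $o(1)$. So we may count on $X$ for (i) at a middle step, on $R$ for (i) at an initial step, and on $B_i\times B_i$ for (ii). In the notation of Lemma \ref{lem:large}, the densities for a given $\ell$ are at most constant multiples of
\[
 \frac{n_2(\ell)}Q+\frac{n_1(\ell)}{\ell Q},\qquad
 \frac{n_2(\ell)+n_3(\ell)}Q,\qquad
 \frac{n_1(\ell)^2}{Q^2},
\]
respectively. In the first case we used that $\iota_i$ maps the $\FF_Q$-points of a fiber uniformly onto a coset of the $\delta_i$-multiples, and that $\ell\nmid\delta_i$. For $L<\ell\leq Q^{1/8}$, these terms sum to $O(1/L)$.

For $\ell>Q^{1/8}$, the term $n_3$ is absent by our exception. A positive integer up to $2Q$ has at most $8$ prime factors in this range, and so $\sum n_1(\ell)\ll Q$. Moreover, $n_2(\ell)\leq n_1(\ell)$, and $n_2(\ell)=0$ unless $\ell\mid Q-1$. By Lemma \ref{lem:large}(2), the sum over this range is $O(Q^{-1/10})$. This proves the claim.

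We choose first $L$ and then $Q$ large, and we find $w\in W_Q$ without bad primes outside $S$. By Lemma \ref{lem:large}(3), we may also assume that, at the center of each $\rho_s$, no $16$ of the points $\iota_1(y_j)$ lie in a subgroup of order at most $2Q^{7/8}$. For each $s$, at most $8$ primes $\ell>Q^{1/8}$ divide the order of the initial group. For each of them, at most $15$ of the $\iota_1(y_j)$ are divisible by $\ell$. Since $d>120r$, there is a $j$ for which the exception occurs in none of the chains $(j,1),\dots,(j,r)$.

\emph{The word.}
Consider the $r$ steps in a given position of these chains, and write $P_s$ and $D_s$ for their points at $w$. By \eqref{eq:step}, we need an integer $m$ with $mP_s=D_s$ for all $s$.

Suppose that the position is not final. A prime $\ell\notin S$ divides at most one of the $r$ group orders, and then the corresponding $P_s$ generates the $\ell$-primary part. For $\ell\in S$, all $D_s$ have trivial $\ell$-primary part. So $m$ exists by the Chinese remainder theorem.

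In the final position, we have $P_s=\iota_2(\gamma_s(0))-\delta_2p^MD_s$. We choose $m$ divisible by the orders of all $\iota_2(\gamma_s(0))$, and with $m\delta_2p^M\equiv-1$ modulo the orders of all $D_s$. This is possible by our choice of $S$.

The composition of the resulting maps $\varphi_{i,p^Mm}$ sends $y_j\circ\rho_s$ to $\gamma_s$ for all $s$.
\end{proof}

\section{Weak Approximation}
\label{sec: main}\label{sec:main}

We first deal with immersive arcs, which is the second theorem of the introduction.

\begin{Theorem}
\label{thm:imm}
Every tuple of immersive arcs centered on smooth fibers of one of the two fibrations is approximable.
\end{Theorem}

\begin{proof}
Arcs lift along \'etale maps, so by Lemma \ref{lem:pull} we may assume that the centers lie in $X^\circ$. The set $\cC$ of all rational curves meeting $X^\circ$ is stable, and it is infinite by \cite[Theorem A]{CGL}. Given $N$, we apply Theorem \ref{thm:sieve}. The jets $\gamma_s'$ lift to the normalization $\PP^1\to C$. The composition of this normalization with $g$ extends to the desired morphism $\PP^1\to X$.
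\end{proof}

From now on, we make the assumptions (1) and (2) of the first theorem, and we fix a nodal fiber $\Gamma$ of $\pi_1$. The next result allows us to put $\Gamma$ in the place of any smooth germ.

\begin{Lemma}
\label{lem:nodal}
Let smooth formal curves be given at points $x_1,\dots,x_r$ on smooth fibers of $\pi_2$, and let $N\geq2$. Then there is a word $g$, regular at smooth points $x_s'$ of $\Gamma$, that maps the germ of $\Gamma$ at $x_s'$ to the given curve at $x_s$ modulo $\fm^N$.
\end{Lemma}

\begin{proof}
First, $\iota_2$ has infinite order at the generic point of $\Gamma$. Otherwise, $\Gamma$ would lie in a torsor under $J_2[e]$ over $B_2$, for some $e$. Near an ordinary fiber, such a torsor is purely inseparable over an \'etale cover of the base. It is thus unibranch at the node of $\Gamma$, which is absurd.

Hence the curves $\varphi_{2,m}(\Gamma)$ are dense in $X$. Let $\cC$ be the set of curves $h(\Gamma)$ meeting $X^\circ$, where $h$ is a word regular at the generic point of $\Gamma$. This set is infinite and stable. For $C=h(\Gamma)$, we choose $C^\circ$ such that each of its points is the image of a smooth point of $\Gamma$ at which $h$ is regular. Then jets in $C^\circ$ lift to $\Gamma$. We conclude by Lemma \ref{lem:pull} and Theorem \ref{thm:sieve}.
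\end{proof}

We can now prove the first theorem of the introduction.

\begin{Theorem}
\label{thm:main}
Every tuple of arcs in $X$ is approximable.
\end{Theorem}

\begin{proof}
Let $K=k((z))$. We call an arc \emph{general} if it lies in no algebraic curve and does not factor through $k[[u]]$ for any $u\in k[[z]]$ of order greater than $1$. General arcs are dense. Indeed, in \'etale coordinates $(u(z),v(z))$ we can first arrange $u'\neq0$. Then $K/k((u))$ is finite and separable. It suffices that $v$ avoids its finitely many proper intermediate fields and the countably many series algebraic over $k(u)$. So we may assume that all $\gamma_s$ are general. Preimages of general arcs under rational self-maps are general, and it suffices to approximate a tuple of preimages under a common self-map.

We view $\gamma_s$ as a $K$-point of the elliptic curve $E_s$ obtained from $\pi_1$ by base change along $\pi_1\circ\gamma_s$. For a large prime $\ell$, the groups $E_s(K)$ are $\ell$-divisible. If $\gamma_s$ is centered at a node of a fiber of $\pi_1$, then so are its $\ell$-division points. Otherwise, their centers take at least $\ell$ values on an irreducible fiber of $\pi_1$. Thus we may assume that all $\gamma_s$ are centered on smooth fibers of $\pi_2$.

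Let $\mu_s$ be the multiplicity of $\gamma_s$, that is, the minimal order along $\gamma_s$ of a function vanishing at its center. We choose a smooth formal curve through this center, with contact order $c_s$ along $\gamma_s$, as follows.
\begin{itemize}
\item If $\mu_s=1$, we take $c_s=2$.
\item If $\mu_s$ is not a power of $p$, we take $c_s=\mu_s$.
\item If $\mu_s>1$ is a power of $p$, we take $c_s>\mu_s$ not divisible by $\mu_s$.
\end{itemize}
For the last case, let $u,v$ be coordinates such that $u$ has order $\mu_s$. We subtract monomials in $u$ from $v$ as long as its order is divisible by $\mu_s$. This process stops, because $\gamma_s$ is general.

Write $c_s=a_se_s$, where $a_s$ is a power of $p$ and $p\nmid e_s$. In all three cases $e_s\geq2$. Moreover, $a_s=1$ if $\mu_s=1$, and $a_s<\mu_s$ otherwise.

We apply Lemma \ref{lem:nodal} with $N>\max c_s$ and pull the arcs back along the resulting word. So we may assume that $\gamma_s$ is centered at a smooth point of $\Gamma$ and meets $\Gamma$ with order $c_s$. Then Tate's uniformization gives $E_s(K)=K^\times/q_s^{\mathbb Z}$, where $q_s$ has order $c_s$, and $\gamma_s$ corresponds to a unit $t_s$. Let $e=\prod e_s$. Since $p\nmid e$, there is a $w_s\in K$ with
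\[
 w_s^{\,e}=t_s\,q_s^{\,e/e_s}.
\]
It has order $a_s$, and it defines an arc that is mapped to $\gamma_s$ by multiplication by $e$ along $\pi_1$. As $0<a_s\leq c_s/2$, this arc is centered at the node of $\Gamma$. The Weierstrass coordinates of the Tate curve are local coordinates of $X$ at the node. Along our arc, they equal $w_s+q_s/w_s$ and $-q_s/w_s$, up to terms of order greater than $a_s$. So the new arc has multiplicity $a_s$.

The node lies on a smooth fiber of $\pi_2$, and thus we can repeat this construction. Eventually all arcs are immersive, and Theorem \ref{thm:imm} applies.
\end{proof}

\begin{Corollary}
Let $\Omega$ be the completion of an algebraic closure of $k((z))$. Then the rational curves on $X$ are dense in $X(\Omega)$ for the analytic topology.
\end{Corollary}

\begin{proof}
The points over finite extensions of $k((z))$ are dense. Each such extension has the form $k((z'))$, and so these points are arcs.
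\end{proof}

\begin{Example}
Let $\ell_1=\{x_0=x_1=0\}$ and $\ell_2=\{x_2=x_3=0\}$ in $\PP^3$. We check that a general quartic $X=\{F=0\}$ containing both lines satisfies our assumptions, for every $p\geq5$.

It is smooth. Its Hasse invariant is the coefficient of $(x_0x_1x_2x_3)^{p-1}$ in $F^{p-1}$. This is non-zero for $F=x_0x_1x_2x_3$, and so the general $X$ is ordinary. Projection from $\ell_i$ defines a fibration $\pi_i$ by plane cubics, with the other line as a section, and $(\pi_1,\pi_2)$ has degree $2$.

No fiber of $\pi_1$ is singular on the section $\ell_2$. On $\ell_1$, this can happen only at the finitely many ramification points of $\pi_1|_{\ell_1}$. It is excluded there by a general choice of the terms of $F$ that are quadratic in $x_0,x_1$.

Now consider the pairs $(X,x)$ with $x\notin\ell_1\cup\ell_2$ such that the section of $X$ by the plane $H_1=\langle\ell_1,x\rangle$ is singular at $x$. They form an irreducible variety, of the same dimension as our linear system. So it suffices to find one pair for which the residual cubic in $H_1$ is irreducible and nodal, and the one in $H_2=\langle\ell_2,x\rangle$ is smooth and ordinary. Let $L=H_1\cap H_2$ and $o_i=L\cap\ell_i$. We choose a cubic in $H_1$ with a node at $x$ that cuts out $2x+o_2$ on $L$, and a smooth ordinary cubic in $H_2$ that cuts out $2x+o_1$. After adding $\ell_1$ and $\ell_2$, respectively, we obtain plane quartics that agree on $L$. They thus lie on a common quartic surface.

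By symmetry, the singular fibers of $\pi_2$ are of type $\mathrm I_1$ as well.
\end{Example}

\begin{Remark}
We close by indicating where the hypotheses enter.
\begin{enumerate}
\item Ordinarity of $X$ is used only through $\Car\alpha_i=\alpha_i$, in Lemmas \ref{lem:cubic} and \ref{lem:eval}. We do not know whether finite height suffices. On supersingular K3 surfaces, differential forms can constrain the jets of rational curves, see \cite{Va}.
\item The section of $\pi_1$ and the conditions on its nodes are needed only for singular arcs and for arcs centered on singular fibers.
\item The ground field enters through Section \ref{sec:sieve}. Over an uncountable field both theorems are false, since the countably many rational curves cannot cover $X$.
\end{enumerate}
\end{Remark}

\end{document}
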